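\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\colim}{\operatorname*{colim}}
\title{The embedding conjecture up to suspension and up to bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We determine the stable embedding codimension of finite $n$-dimensional complexes: every sufficiently high suspension of such a complex embeds in Euclidean space up to homotopy in codimension $n-\alpha(n)+1$, and this is optimal for every $n$. Equivalently, the Spanier--Whitehead $(2n-\alpha(n))$-dual of an $n$-complex is always a space.

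We also show that every $n$-dimensional Spin, Spin$^c$, String or symplectic bordism class contains a manifold that embeds smoothly in $\R^{2n-\alpha(n)+1}$. The same holds for every infinite loop structure of finite type with $w_1=w_3=0$. Both results follow from one lifting theorem for commutative Thom spectra.
\end{abstract}

\maketitle

\section{Introduction}

By Whitney's theorem, every closed smooth $n$-manifold embeds in $\R^{2n}$. Characteristic classes suggest that the optimal bound depends on the number $\alpha(n)$ of ones in the binary expansion of $n$. Massey showed that the normal Stiefel--Whitney classes vanish above degree $n-\alpha(n)$ \cite{Massey}. Building on work of Brown, Gitler and Peterson, R.~Cohen proved that every closed $n$-manifold with $n>1$ immerses in $\R^{2n-\alpha(n)}$ \cite{Cohen85}. The \emph{embedding conjecture} predicts an embedding in $\R^{2n-\alpha(n)+1}$. The embedding problem is open; see \cite{Cohen22} for a survey. The conjecture is known for $r$-connected manifolds with $\alpha(n)\leq2r+1$, by Cohen's theorem and a theorem of Hirsch and Glover \cite{BG71}.

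In this paper, we study two classical variants of the problem. The first concerns arbitrary finite complexes, considered up to suspension and homotopy equivalence. Write $DK$ for the Spanier--Whitehead dual of the reduced suspension spectrum of $K$. If $\Sigma^jK$ is homotopy equivalent to a subpolyhedron of $\R^{m+j+1}$, then $\Sigma^mDK$ is the suspension spectrum of the complement in $S^{m+j+1}$. Desuspension of the dual was used as an obstruction to embedding by Peterson \cite{Peterson} and Hilton--Spanier \cite{HS}. Cooke \cite{Cooke}, Connolly--Williams \cite{CW} and Klein \cite{KleinSphere} obtained sufficient conditions for embedding up to homotopy.

One is led to ask for the least $m$ such that $\Sigma^mDK$ is a suspension spectrum for \emph{every} $n$-complex $K$. Freudenthal's theorem gives $m\leq2n-1$, and Steenrod operations give $m\geq2n-\alpha(n)$. For smooth manifolds, Cohen's theorem supplies a dual in the smaller dimension, namely the Thom space of the normal bundle of an immersion. To our knowledge, the question has remained open for general complexes. Our first main result answers it.

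\begin{thm}\label{thm:dual}
Let $n\geq1$, and let $K$ be a connected finite CW complex of dimension at most $n$. Then $\Sigma^{2n-\alpha(n)}DK$ is equivalent to the suspension spectrum of a finite complex. For every $n$, the number $2n-\alpha(n)$ is the least one with this property.
\end{thm}

\begin{cor}\label{cor:stable}
For $K$ as above and all sufficiently large $j$, the suspension $\Sigma^jK$ is homotopy equivalent to a compact subpolyhedron of $\R^{2n-\alpha(n)+1+j}$. For every $n$, there is a $K$ for which this dimension cannot be lowered for any $j$.
\end{cor}

Suspension cannot be omitted: $(S^1\vee S^1)^n$ does not embed in $\R^{2n-1}$ up to homotopy \cite{BKK}.

The second variant concerns manifolds up to bordism. R.~L.~W.~Brown proved the embedding conjecture up to unoriented bordism by embedding explicit generators of the bordism ring \cite{Brown}. This method is unavailable for structures such as String or $Sp$, whose bordism rings are not known. Our second main result does not require generators.

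\begin{thm}\label{thm:bordism}
Let $B$ be a connected infinite loop space with finitely generated homotopy groups, and let $\nu\colon B\to BO$ be an infinite loop map with $w_1(\nu)=w_3(\nu)=0$. Let $n\geq1$.
\begin{enumerate}
\item A closed smooth $n$-manifold with an $\alpha(n)$-connected normal $B$-structure $M\to B$ embeds smoothly in $\R^{2n-\alpha(n)+1}$.
\item Every $n$-dimensional $B$-bordism class contains a manifold that embeds smoothly in $\R^{2n-\alpha(n)+1}$.
\end{enumerate}
\end{thm}

Here $BO$ has the Whitney sum structure. The theorem applies to Spin, Spin$^c$, String, $U$, $SU$ and $Sp$, and to all higher connective covers of $BO$ and $BU$. It does not cover $BSO$, and we do not prove the embedding conjecture for arbitrary manifolds.

Both theorems are deduced from Theorem~\ref{thm:lift}. We use the Tate diagonal to filter a Thom spectrum, so that the obstructions in question vanish on classes of high filtration. We then show that every $n$-dimensional class has filtration at least $\alpha(n)$, in a suitable sense. The source of the function $\alpha$ is Serre's computation of the cohomology of $K(\Z/2,d)$, whose generators lie in degrees that are sums of $d$ powers of two. This fact also underlies \cite{Massey} and the work of Brown--Gitler \cite{BrownGitler}. We use it to restrict the $E_\infty$-cells of the Thom spectrum, which controls the obstructions of all orders at once. Cohen's theorem is not used.

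Section~\ref{sec:filtrations} fixes conventions and compares two filtrations on Tate spectra. Section~\ref{sec:postnikov} contains the homological computation. We prove the lifting theorem in Section~\ref{sec:lifting} and apply it to complexes and manifolds in Section~\ref{sec:applications}.

\section{Filtrations and the Tate construction}\label{sec:filtrations}

In Sections~\ref{sec:filtrations}--\ref{sec:lifting}, we work in the $\infty$-category of $2$-complete spectra, with unit $S$. We put $H=H\F$, and homology has coefficients in $\F$. Commutative ring spectra are $E_\infty$-rings.

Actions of $C_2$ are Borel actions, and $\sigma$ is the sign representation. We abbreviate $Z^{tC_2}$ to $Z^t$, and write $NZ$ for $Z\otimes Z$ with the swap action. The Tate diagonal $Z\to(NZ)^t$ is a lax symmetric monoidal transformation \cite[Chapter~III]{NS}. The Tate construction of a bounded below spectrum is unchanged by $2$-completion.

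A filtered spectrum is a sequence $V^0\leftarrow V^1\leftarrow\cdots$, and tensor products are formed by Day convolution. Ordinary spectra have the constant filtration. Call $V$ \emph{diagonally connective} if each $V^k$ is $k$-connective. These objects are closed under tensor products and colimits. They define a $t$-structure whose truncation $\tau_{<*}V$ has $k$-th term $\tau_{<k}V^k$. We use the filtered commutative rings
\[
A^k=\tau_{\geq k}S,\qquad (A')^k=\tau_{\geq2k}S,
\]
together with the natural map $A'\to A$.

For a connective spectrum $Z$ of finite type, put
\[
F^uZ=\operatorname{Tot}\,\tau_{\geq u}(Z\otimes H^{\otimes\bullet+1}),
\]
so that $F^uZ=Z$ for $u\leq0$. This is the d\'ecalage of the Adams filtration, or the filtered form of Pstr\k{a}gowski's synthetic analogue \cite{Pst}. It has the following standard properties.
\begin{enumerate}
\item[(F1)] The functor $F^*$ is lax symmetric monoidal, as is the natural map $\tau_{\geq*}Z\to F^*Z$. A map inducing an isomorphism on $H_i$ for $i<u$ induces an equivalence on $Z/F^uZ$.
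\item[(F2)] The $F^*S$-module $F^*Z$ is built from cells $\Sigma^eF^{*-e}S$, one for each basis element of $H_eZ$. We have $F^*Z\otimes_{F^*S}F^*Z'\simeq F^*(Z\otimes Z')$ and $F^*(Z\otimes H)\simeq\tau_{\geq*}(Z\otimes H)$.
\item[(F3)] We have $\pi_{u-s}\gr^uF^*S=\operatorname{Ext}_{\mathcal A}^{s,u}(\F,\F)$, where $\mathcal A$ is the Steenrod algebra. For $u\geq0$, the spectrum $F^uS$ is connective, its zeroth Postnikov section is $F^uH\Z=H(2^u\Z_2)$, and $\pi_eF^uS=0$ for $0<e<u/2$.
\end{enumerate}
Property (F2) follows from a minimal cell structure on $Z$, since $F^*$ preserves cofiber sequences that are short exact in homology. The last assertion of (F3) follows from Adams' vanishing theorem \cite{Adams}, in the weak form $\operatorname{Ext}^{s,u}_{\mathcal A}(\F,\F)=0$ for $0<u-s<s$.

For $G^*=\tau_{\geq*}$ or $G^*=F^*$, the Tate diagonal gives lax symmetric monoidal transformations
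\begin{equation}\label{eq:frob}
G^kZ\longrightarrow(NG^kZ)^t\longrightarrow(G^{2k}NZ)^t,
\end{equation}
compatible with $\tau_{\geq*}\to F^*$. Taking $Z=S$ gives a ring map $A\to(A')^t$. If $V$ is an $A'$-module with $C_2$-action, we always regard $V^t$ as an $A$-module through this map.

The spectrum $F^{2k}Z$ need not be $k$-connective. The next two lemmas show that the Tate construction does not see this defect.

\begin{lemma}\label{lem:two}
Let $Z$ be a connective spectrum of finite type with $C_2$-action, and let $V$ be an $A'$-module with $C_2$-action. The map
\[
(\tau_{<*}F^{2*}Z)\otimes_{A'}V\longrightarrow(\tau_{<*}Z)\otimes_{A'}V
\]
induces zero on the homotopy groups of Tate spectra in every filtration.
\end{lemma}

\begin{proof}
For $\epsilon=0,1$, consider the $A'$-module $T_\epsilon Z=\tau_{<*}F^{2*-\epsilon}Z$. The map $T_0Z\to\tau_{<*}Z$ factors through $T_1Z$. By (F2) and (F3), the fiber of $F^uZ\to F^u(Z\otimes H\Z)$ is built from the spectra $\Sigma^e\tau_{\geq1}F^{u-e}S$ with $e\geq0$. It is therefore $\lceil u/2\rceil$-connective, and $T_\epsilon Z\simeq T_\epsilon(Z\otimes H\Z)$.

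Let $\tilde2\in\pi_0F^1S$ be the lift of $2$. Multiplication by $\tilde2$ is an equivalence $F^{u-1}H\Z\to F^uH\Z$ for $u\geq1$. By (F2), the cofiber of
\[
\tilde2\colon F^{2k-1}(Z\otimes H\Z)\longrightarrow F^{2k}(Z\otimes H\Z)
\]
is $2k$-connective. Hence $\tilde2\colon T_1Z\to T_0Z$ is an equivalence; in filtration zero both sides vanish. Its composite with $T_0Z\to T_1Z$ is multiplication by $2$.

The map in the statement thus factors through multiplication by $2$ on $T_1(Z\otimes H\Z)\otimes_{A'}V$. This is a filtered $H\Z$-module with $C_2$-action. Its Tate homotopy groups are modules over $\pi_0(H\Z)^t=\F$, so they are killed by $2$.
\end{proof}

\begin{lemma}\label{lem:inj}
If $V$ is an $A$-module with $C_2$-action, then $V^t\to V^t\otimes_AF^*S$ is injective on homotopy groups in every filtration.
\end{lemma}

\begin{proof}
Put $F'=F^{2*}S$. By \eqref{eq:frob}, the map $V^t\to(V\otimes_{A'}F')^t$ factors through the map in the statement. It suffices to show that the connecting map
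\[
\partial\colon V\otimes_{A'}(F'/A')\longrightarrow\Sigma V
\]
is zero on Tate homotopy groups. The map $V\to V\otimes_{A'}A$ has a retraction, so $\partial$ factors through the map to $V\otimes_{A'}(S/A)$. Now $S/A=\tau_{<*}S$, and $A'$ is diagonally connective. Hence $F'/A'\to S/A$ factors through $\tau_{<*}F'\to\tau_{<*}S$. Apply Lemma~\ref{lem:two} with $Z=S$.
\end{proof}

\section{The homology of a Postnikov tower}\label{sec:postnikov}

Fix $n\geq1$. We repeatedly use $\alpha(a+b)\leq\alpha(a)+\alpha(b)\leq\alpha(a)+b$ and $\alpha(2a)=\alpha(a)$.

\begin{defi}
A triple $(m,u,k)$ of nonnegative integers is \emph{admissible} if
\[
m>n\qquad\text{or}\qquad\alpha(m)\leq k+m-u.
\]
For $k\geq1$, a space $B$ over $BO$ is \emph{$k$-trivial} if it is $(k-1)$-connected and $\pi_kB\to\pi_kBO$ is zero.
\end{defi}

Admissible triples are closed under addition and under increasing $m$.

We regard a connected graded commutative $\F$-algebra $R$ as a commutative algebra in graded $H$-modules, placing $R_u$ in dimension $u$ and grading $u$. For a map $R'\to R$, let $L(R/R')$ be the $E_\infty$ cotangent complex \cite{Basterra}, tensored over $R$ with $\F$. Write $L(R)=L(R/\F)$. We say that $(m,u)$ \emph{occurs} in a graded $H$-module if $\pi_m$ is nonzero in grading $u$.

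\begin{lemma}\label{lem:hopf}
Let $R$ be a connected commutative Hopf algebra of finite type over $\F$, with Poincar\'e series $\prod_i(1+z^{e_i})$. If $(m,u)$ occurs in $L(R)$, then for some $i$ and some $r\geq0$,
\[
u=2^re_i,\qquad m\geq u+2^r-1.
\]
\end{lemma}

\begin{proof}
By Borel's theorem \cite{MM}, $R$ is a tensor product of algebras $\F[x]$ and $\F[x]/(x^{2^h})$. Each of these is an iterated flat extension of exterior algebras on the nonzero powers $x^{2^j}$. The degrees of these powers are the $e_i$, since the Poincar\'e series determines them. By transitivity and base change, we may assume that $R=\F[y]/(y^2)$ with $|y|=e$.

The complex $L(R)$ is the stabilization of the augmentation ideals of the iterated bar constructions of $R$ \cite{BM}. Its part in grading $je$ is therefore
\[
\Sigma^{je}\colim_q\Sigma^{-q}\Lambda^j\bigl(\widetilde{\mathbb F}_2[S^q_\bullet]\bigr),
\]
and it vanishes in other gradings. If $j$ is not a power of two, some $\binom ji$ with $0<i<j$ is odd. Then $\Lambda^j$ is a retract of $\Lambda^i\otimes\Lambda^{j-i}$, whose value on this simplicial vector space is $2q$-connective. The colimit therefore vanishes, as in \cite{DP}. For every $j$, the d\'ecalage equivalence $\Lambda^j(C[1])\simeq\Gamma^j(C)[j]$ of derived functors \cite[I.4.3]{Illusie} shows that $\Lambda^j(\widetilde{\mathbb F}_2[S^q_\bullet])$ is $(q+j-1)$-connective. This gives the bound on $m$.
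\end{proof}

\begin{prop}\label{prop:tower}
Let $(B,\nu)$ be as in Theorem~\ref{thm:bordism}. There are maps of connected infinite loop spaces of finite type
\[
*=B_0\longrightarrow B_1\longrightarrow\cdots\longrightarrow B_l=B
\]
and integers $k_1\geq\cdots\geq k_l\geq1$ with the following properties. The space $B_i$ is $k_i$-trivial, and $(m,u,k_i)$ is admissible whenever $(m,u)$ occurs in $L(H_*B_i/H_*B_{i-1})$.
\end{prop}

\begin{proof}
Let $B_1$ be the $(n+1)$-connected cover of $B$, and put $k_1=n+1$. Only pairs with $m>n$ occur in this step. For $d=n+1,n,\dots,1$, we restore the group $\pi_dB$ as follows. First restore the kernel of $\pi_dB\to\pi_dBO$, in steps whose quotients are infinite cyclic or of prime order. Assign $k=d$ to these steps. Then restore the image in $\pi_dBO$, if it is nonzero, and assign $k=d-1$ to this step. Since $w_1(\nu)=0$, the last kind of step does not arise for $d=1$. The spaces obtained are $k$-trivial, and the integers $k$ do not increase.

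Each step is a fibration of connected infinite loop spaces
\[
B'\longrightarrow B''\longrightarrow K(\pi,d).
\]
If $\pi$ has odd order, $H_*B'\to H_*B''$ is an isomorphism. We may therefore assume that $\pi$ is $\Z$ or $\Z/2$.

By Serre's computation \cite{Serre}, $H^*K(\pi,d)$ is primitively generated, and its primitives are spanned by the classes $\Sq^I\iota$. Their degrees $e$ are sums of $d$ powers of two, so $\alpha(e)\leq d$. If $\pi=\Z$ and $d\geq2$, two of these powers coincide, so $\alpha(e)\leq d-1$.

Let $\mathcal I$ be the image and $\mathcal J$ the Hopf kernel of $H^*K(\pi,d)\to H^*B''$. Both are primitively generated. The primitives of $\mathcal I$ are a quotient of those of $H^*K(\pi,d)$, and $\mathcal I$ has Poincar\'e series $\prod_p(1+z^{|p|})$, with $p$ running over a basis of its primitives \cite{MM}. The algebra $\mathcal J$ is polynomial on primitives $g$. Indeed, it is trivial if $K(\pi,d)=S^1$, and otherwise it is a Hopf subalgebra of a polynomial algebra.

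We claim that
\begin{equation}\label{eq:primitives}
\alpha(|p|)\leq k\quad\text{for every nonzero primitive }p\in\mathcal I.
\end{equation}
This is clear unless $k=d-1$ and $\pi=\Z/2$. In that case $d\equiv1,2\pmod8$, and $\iota$ is pulled back from the $(d-1)$-connected cover of $BO$. If $d=2$, then $\iota$ maps to $w_2(\nu)$, and $\Sq^1w_2(\nu)=0$ by hypothesis. The only primitives of $\mathcal I$ are then the powers $\iota^{2^j}$, and \eqref{eq:primitives} follows.

Suppose that $d\geq9$. The first $k$-invariant of the cover of $BO$ is $\Sq^2$ or $\beta\Sq^2$, so $\Sq^3\iota$ maps to zero in $\mathcal I$. Let $e=2^{a_1}+\cdots+2^{a_d}$ with the $a_i$ distinct. Sending $\iota$ to $x_1\cdots x_d\in H^*(\R P^\infty)^d$ embeds the primitives of $H^*K(\Z/2,d)$ into the symmetric polynomials whose exponents are all powers of two. Thus the primitives of degree $e$ form a space of dimension at most one. Under the Milnor coaction $x\mapsto\sum_ax^{2^a}\otimes\xi_a$, the coefficient of $\prod_ix_i^{2^{a_i}}$ in the image of $\Sq^3(x_1\cdots x_d)$ is
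\[
\sum_T\ \prod_{i\in T}\xi_{a_i-1}^2\prod_{i\notin T}\xi_{a_i}.
\]
Here $T$ runs over the three-element subsets of $\{i:a_i\geq1\}$. The sum is nonempty. Its terms are distinct, because the $\xi_a$ with $a\geq1$ and odd exponent determine $T$. Hence some Steenrod operation takes $\Sq^3\iota$ to the nonzero primitive of degree $e$. This primitive maps to zero in $\mathcal I$, which proves \eqref{eq:primitives}.

We now follow Smith's argument \cite{Smith}. The fibration is principal with connected fiber, so its Eilenberg--Moore spectral sequence converges \cite{Dwyer}. A connected Hopf algebra is free over each Hopf subalgebra, and therefore
\[
E_2=(H^*B''/\!/\mathcal I)\otimes\operatorname{Tor}^{\mathcal J}(\F,\F).
\]
This algebra is generated in homological degrees $0$ and $1$, so the spectral sequence collapses. The image of $H^*B''$ in $H^*B'$ is $H^*B''/\!/\mathcal I$. Dually, the Hopf cokernel of $H_*B'\to H_*B''$ is the dual $\mathcal I^\vee$, and the Hopf kernel $\mathcal N$ has Poincar\'e series $\prod_g(1+z^{|g|-1})$.

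Factor $H_*B'\to H_*B''$ through its image. Transitivity and flat base change give a cofiber sequence
\[
\Sigma L(\mathcal N)\longrightarrow L(H_*B''/H_*B')\longrightarrow L(\mathcal I^\vee).
\]
We apply Lemma~\ref{lem:hopf} to the outer terms. A pair occurring on the right has $m\geq u$ and, by \eqref{eq:primitives}, $\alpha(u)\leq k$. Thus $\alpha(m)\leq k+m-u$. A pair occurring on the left has $u=2^r(|g|-1)$ and $m\geq2^r|g|$. Since $\alpha(|g|)\leq d\leq k+1$, we obtain
\[
\alpha(m)\leq\alpha(|g|)+m-2^r|g|\leq k+1+m-u-2^r\leq k+m-u.\qedhere
\]
\end{proof}

\section{A lifting theorem for Thom spectra}\label{sec:lifting}

\subsection{The filtration}

For a space $B$ with a map $\nu\colon B\to BO$, put
\[
X=\colim_{b\in B}S^{\nu_b},\qquad\Delta=\colim_{b\in B}N(S^{\nu_b}),
\]
where $\nu$ has virtual rank zero. Thus $X$ is the Thom spectrum of $\nu$, and $\Delta$ is that of $\nu\otimes(1+\sigma)$. The diagonal of $B$ induces an equivariant map $\Delta\to NX$. The fiberwise Tate diagonals assemble to a map $X\to\Delta^t$ lifting the Tate diagonal of $X$. If $\nu$ is trivial, this is the canonical map $X\to X^t$ for the trivial action. These constructions are lax symmetric monoidal in $(B,\nu)$.

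Using \eqref{eq:frob}, define filtered spectra
\[
Q^k=(\tau_{\geq k}\Delta)^t\times_{(\tau_{\geq k}NX)^t}\tau_{\geq k}X,\qquad
P^k=X\times_{Q^0}Q^k.
\]
Then $P^0=X$, and $P$ is lax symmetric monoidal in $(B,\nu)$. For $B=*$ we have $P=A$. The definition gives
\begin{equation}\label{eq:quotient}
X/P^k\simeq(\tau_{<k}\Delta)^t\times_{(\tau_{<k}NX)^t}\tau_{<k}X.
\end{equation}
It also gives a natural cofiber sequence of $A$-modules
\begin{equation}\label{eq:theta}
P^*\longrightarrow\tau_{\geq*}X\xrightarrow{\ \theta\ }(V^*)^t,\qquad V^k=\fib(\tau_{<k}\Delta\to\tau_{<k}NX).
\end{equation}

\begin{thm}\label{thm:lift}
Let $(B,\nu)$ be as in Theorem~\ref{thm:bordism}, and let $E$ be a connective spectrum of finite type. Then
\[
\pi_n(F^*E\otimes_AP)^{\alpha(n)}\longrightarrow\pi_n(E\otimes X)
\]
is surjective.
\end{thm}

\subsection{Two lemmas}

Put $\widetilde P=F^*S\otimes_AP$. The map $P\to\tau_{\geq*}X$ induces $\widetilde P\to F^*X$.

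\begin{lemma}\label{lem:trivial}
If $B$ is $k$-trivial and of finite type, then the maps
\[
S/F^kS\longrightarrow X/\widetilde P^k\longrightarrow X/F^kX
\]
are equivalences.
\end{lemma}

\begin{proof}
We may take the $k$-skeleton of $B$ to be a wedge of $k$-spheres, on which $\nu$ is trivial. The maps from $S$ to $X$, $\Delta$ and $NX$ are therefore isomorphisms on $\pi_i$ for $i<k$. By \eqref{eq:quotient}, $A\to P$ is an equivalence on $\gr^j$ for $j<k$. This remains true after tensoring over $A$ with $F^*S$, so the first map is an equivalence. The composite is an equivalence by (F1).
\end{proof}

\begin{lemma}\label{lem:cells}
Let $B'\to B''\to BO$ be maps of connected infinite loop spaces of finite type, with Thom spectra $X'$ and $X''$. As a commutative $F^*S$-algebra, $F^*X''$ is obtained from $F^*X'$ by attaching $E_\infty$-cells. The dimension $m$ and filtration $u$ of each cell form a pair occurring in $L(H_*B''/H_*B')$.
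\end{lemma}

\begin{proof}
This is the usual construction of a minimal cell structure; compare \cite{GKRW}. For an $F^*S$-module $W$, put $\mathcal HW=\gr(W\otimes_{F^*S}F^*H)$. This functor is symmetric monoidal and preserves colimits. By (F2) and the Thom isomorphism, it takes $F^*X'\to F^*X''$ to the algebra map $H_*B'\to H_*B''$.

By (F3), the Rees ring $\bigoplus_{u\in\Z}\pi_0F^uS$ is a graded local Noetherian ring with residue field $\F$. If $W$ is of finite type and levelwise $m$-connective, then $\pi_m\mathcal HW$ is the reduction of $\pi_mW$ to this residue field. By Nakayama's lemma, $\mathcal H$ detects connectivity.

Suppose that we have constructed $F^*X'\to R\to F^*X''$ of finite type, and that the module cofiber $W$ of the second map is $m$-connective with $m\geq1$. Initially we take $R=F^*X'$. The Hurewicz theorem for the cotangent complex \cite{Basterra} gives
\[
\pi_m\mathcal HW\cong\pi_mL(H_*B''/\mathcal HR).
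\]
Lift a homogeneous basis to $\pi_mW$, and attach the corresponding $E_\infty$-cells to $R$. This removes $\pi_m$ from the cotangent complex and leaves its other homotopy groups unchanged. The new cofiber is $(m+1)$-connective. Passing to the colimit proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}

We use spectra with two filtrations, indexed by $(u,k)\in\mathbb N^2$, and call $k$ the \emph{weight}. Restriction to $u=0$ and restriction to $k=0$ are symmetric monoidal and preserve colimits. For an infinite loop space over $BO$, define bifiltered commutative rings
\[
\mathbb S^{u,k}=F^{\max(u,k)}S,\qquad
\mathbb P^{u,k}=F^{\max(u,k)}X\times_{F^kX}\widetilde P^k.
\]
Then $\mathbb P$ is an $\mathbb S$-algebra with $\mathbb P^{*,0}=F^*X$ and $\mathbb P^{0,*}=\widetilde P$. A module cell of type $(m,u,k)$ is the free $\mathbb S$-module on a generator of dimension $m$ in bifiltration $(u,k)$. Its value at $(u',k')$ is
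\begin{equation}\label{eq:cell}
\Sigma^mF^{\max(u'-u,\,k'-k)}S.
\end{equation}

Attaching an $E_\infty$-cell of type $(m,u,k)$ to an algebra $C$ produces a $C$-module filtered by the modules $C\otimes(S^m)^{\otimes r}_{h\Sigma_r}$, shifted by $(ru,rk)$. Consequently, an algebra built from $\mathbb S$ by admissible $E_\infty$-cells of weight at least $k$ is also built from $\mathbb S$ by admissible module cells of weight at least $k$.

Take $B_i$ and $k_i$ from Proposition~\ref{prop:tower}. We construct maps of commutative $\mathbb S$-algebras $C_i\to\mathbb P(B_i)$ which are equivalences in weight zero, with $C_i$ built from admissible $E_\infty$-cells of weight at least $k_i$. Start with $C_0=\mathbb S$.

Given $C_{i-1}$, put $k=k_i$ and $\mathbb P=\mathbb P(B_i)$. Lemma~\ref{lem:cells} gives a sequence of cell attachments that turns $C_{i-1}^{*,0}$ into $\mathbb P^{*,0}$. We lift them in order, giving each cell weight $k$. Let $C\to\mathbb P$ be the algebra constructed so far. The next cell, together with its map to $\mathbb P^{*,0}$, is specified by an element of $\pi_m(\mathbb P^{u,0}/C^{u,0})$. Consider the maps
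\[
\mathbb S^{u,0}/\mathbb S^{u,k}\longrightarrow C^{u,0}/C^{u,k}\longrightarrow\mathbb P^{u,0}/\mathbb P^{u,k}.
\]
The first is an equivalence by \eqref{eq:cell}, since all cells of $C/\mathbb S$ have weight at least $k$. By Lemma~\ref{lem:trivial}, the last term is $F^uX/F^{\max(u,k)}X$, where $X$ is the Thom spectrum of $B_i$. The composite is thus an equivalence by (F1). It follows that
\[
\mathbb P^{u,k}/C^{u,k}\simeq\mathbb P^{u,0}/C^{u,0},
\]
so the cell lifts to weight $k$. Its type is admissible by Proposition~\ref{prop:tower}. This constructs $C_i$.

Now put $\mathbb E^{u,k}=F^{\max(u,k)}E$. By (F2), this module is built from cells of type $(e,e,e)$, which are admissible. Hence $W=\mathbb E\otimes_{\mathbb S}C_l$ is built from admissible cells. We claim that $W^{n,0}/W^{n,\alpha(n)}$ is $(n+1)$-connective. It suffices to check this for one cell. If $m>n$, it follows from \eqref{eq:cell} and (F3). If $m\leq n$, then
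\[
\alpha(n)\leq\alpha(m)+n-m\leq k+n-u,
\]
so the values \eqref{eq:cell} at $(n,\alpha(n))$ and $(n,0)$ agree. This proves the claim.

By (F1), every $x\in\pi_n(E\otimes X)$ lifts to $F^n(E\otimes X)=W^{n,0}$. By the claim, it lifts further to $W^{n,\alpha(n)}$. Its image under
\[
W^{n,\alpha(n)}\longrightarrow W^{0,\alpha(n)}\longrightarrow(F^*E\otimes_{F^*S}\widetilde P)^{\alpha(n)}=(F^*E\otimes_AP)^{\alpha(n)}
\]
is the required lift.\qed

\section{Applications}\label{sec:applications}

We write $\alpha=\alpha(n)$ and note that $n\geq2\alpha+1$ for $n\geq4$. The geometric obstructions below are formed in uncompleted spectra. Each is controlled by a class in a Tate spectrum, which may be computed after $2$-completion.

\subsection{Duals of finite complexes}

For a spectrum $Z$, let $\delta_Z$ be the composite
\[
Z\longrightarrow(NZ)^t\longrightarrow\Sigma(NZ)_{hC_2}.
\]
This is the first connecting map in the Goodwillie tower of $\Sigma^\infty\Omega^\infty Z$. We use the following theorem of Klein \cite[Theorem~A]{KleinModuli}; see \cite[Section~1.4]{Nervo} for its formulation through the Tate diagonal. If $Z$ is $r$-connected with $r\geq1$, has dimension at most $3r+2$, and satisfies $\delta_Z=0$, then $Z$ is a suspension spectrum. The space may be taken simply connected, and it is then homotopy finite if $Z$ is finite.

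\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Suppose first that $n\leq3$. Since $\Sq^2$ vanishes on $H^1K$, the spectrum $\Sigma^\infty K$ is a wedge of spheres and Moore spectra. So is $\Sigma^{2n-\alpha}DK$. It is a wedge of copies of $S^0$ for $n=1$, and is $1$-connective for $n=2,3$. Hence it is a suspension spectrum.

Let $n\geq4$. Put $c=n-\alpha$ and $E=\Sigma^nDK$, so that $E$ has cells in dimensions $0,\dots,n-1$. The spectrum $Z=\Sigma^cE$ is $(c-1)$-connected, with $c\geq2$, and has dimension at most $n+c-1\leq3c-1$. It suffices to prove that $\delta_Z=0$.

We also write $K$ for $\Sigma^\infty K$ with trivial $C_2$-action. Let $y\in\pi_n(E\otimes K)$ be the coevaluation. Under duality, $\delta_Z$ corresponds to the image of $y$ under
\[
E\otimes K\longrightarrow(NE\otimes K)^t\simeq(S^{c\sigma}\otimes NE\otimes K)^t\longrightarrow\Sigma(S^{c\sigma}\otimes NE\otimes K)_{hC_2}.
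\]
As $c+\alpha=n$, the group $\pi_n$ of the last term is unchanged when $NE\otimes K$ is replaced by $\tau_{<\alpha}(NE\otimes K)$. We must therefore show that $y$ maps to zero in $\pi_n(\tau_{<\alpha}(NE\otimes K))^t$.

Take $B=\Omega^\infty\Sigma^\infty K$ with $\nu$ trivial. Then $X=\Delta=\Sigma^\infty_+B$ has $K$ as a retract. By Theorem~\ref{thm:lift}, the image of $y$ in $\pi_n(E\otimes X)$ lifts to filtration $\alpha$ of $F^*E\otimes_AP$. The retraction and \eqref{eq:frob} give filtered maps
\[
F^*E\otimes_AP\longrightarrow F^*E\otimes_A(\tau_{\geq*}K)^t\longrightarrow(F^{2*}NE\otimes_{A'}\tau_{\geq*}K)^t\longrightarrow(\tau_{<*}(NE\otimes K))^t.
\]
They take this lift to the class in question.

The object $\tau_{\geq*}NE\otimes_{A'}\tau_{\geq*}K$ is diagonally connective. Hence the map $NE\otimes_{A'}\tau_{\geq*}K\to\tau_{<*}(NE\otimes K)$ factors through $\tau_{<*}NE\otimes_{A'}\tau_{\geq*}K$. The last arrow above consequently factors through the map of Lemma~\ref{lem:two}, for the spectrum $NE$ and $V=\tau_{\geq*}K$. It is zero on homotopy groups, so $\delta_Z=0$.

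For optimality, write $n=2^{a_1}+\cdots+2^{a_\alpha}$ and take $K=\R P^{2^{a_1}}\wedge\cdots\wedge\R P^{2^{a_\alpha}}$. The conjugate total square satisfies $\chi(\Sq)x=\sum_jx^{2^j}$ for $|x|=1$. Thus $\chi(\Sq^{n-\alpha})(x_1\cdots x_\alpha)$ is the top class of $K$. Dually, $\Sq^{n-\alpha}$ is nonzero on $H^{m-n}(\Sigma^mDK)$. If $\Sigma^mDK$ is a suspension spectrum, instability forces $m-n\geq n-\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Put $m=2n-\alpha$, and choose a finite polyhedron $C$ with $\Sigma^\infty C\simeq\Sigma^mDK$. For large $j$, embed $C$ in $S^{m+j+1}$ in codimension at least three. Let $K'$ be the complement of an open regular neighborhood. It is a simply connected compact subpolyhedron of $\R^{m+j+1}$, and Alexander duality gives $\Sigma^\infty K'\simeq\Sigma^{m+j}DC\simeq\Sigma^\infty\Sigma^jK$. Thus $K'$ is $j$-connected. For $j\geq n$, Freudenthal's theorem realizes this equivalence by a map $\Sigma^jK\to K'$, which is a homotopy equivalence.

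Conversely, an embedding of $\Sigma^jK$ in $\R^{m+j}$ up to homotopy would make $\Sigma^{m-1}DK$ a suspension spectrum. Optimality now follows from Theorem~\ref{thm:dual}.
\end{proof}

\subsection{Embeddings of manifolds}

For a closed $n$-manifold $M$, apply Section~\ref{sec:lifting} to $\nu=\R^n-TM$. Let $[M]\in\pi_nX$ be the Pontryagin--Thom class. Since $\alpha\leq n$, we may regard it as an element of $\pi_n\tau_{\geq\alpha}X$ and apply the map $\theta$ of \eqref{eq:theta}.

\begin{lemma}\label{lem:haefliger}
If $n\geq4$ and $\theta[M]=0$ in $\pi_n(V^\alpha)^t$, then $M$ embeds smoothly in $\R^{2n-\alpha+1}$.
\end{lemma}

\begin{proof}
Put $c=n-\alpha+1$ and $m=n+c$. Let $U$ be the complement of an invariant open tubular neighborhood of the diagonal in $M\times M$. Haefliger's theorem \cite{Haefliger} states that, for $2m\geq3(n+1)$, an equivariant map $U\to S(m\sigma)$ yields a smooth embedding $M\to\R^m$. When $\dim U<2(m-1)$, such a map exists if the stable cohomotopy Euler class of $m\sigma$ over $U/C_2$ vanishes \cite[Part~II, Section~4]{CJ}. Both inequalities hold because $n\geq2\alpha+1$.

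Let $Y$ be the cofiber of $\Delta\to NX$. Dualize the cofiber sequence $U_+\to(M\times M)_+\to M^{TM\otimes\sigma}$. Equivariant Atiyah duality gives $Y\simeq S^{n+n\sigma}\otimes D(U_+)$. It identifies the unit of $D(U_+)$ with
\[
S^{n+n\sigma}\xrightarrow{N[M]}NX\longrightarrow Y.
\]
The Euler class is the restriction of this map to $S^{n-c\sigma}$. Since $S^{n+n\sigma}$ is $\alpha$-connective, the Euler class lifts to an element
\[
e\in\pi_n(S^{c\sigma}\otimes\tau_{\geq\alpha}Y)^{hC_2}.
\]

The image of $e$ in $\pi_n(\tau_{\geq\alpha}Y)^t$ is the image of $[M]$ under $\tau_{\geq\alpha}X\to(\tau_{\geq\alpha}NX)^t\to(\tau_{\geq\alpha}Y)^t$. By hypothesis, $[M]$ lifts to $P^\alpha$. Its image in the middle term therefore comes from $(\tau_{\geq\alpha}\Delta)^t$, and maps to zero in the last term. Thus $e$ comes from $\pi_n(S^{c\sigma}\otimes\tau_{\geq\alpha}Y)_{hC_2}$. This group vanishes, because $c+\alpha=n+1$.
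\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bordism}]
For $n\leq3$, every closed $n$-manifold embeds in $\R^{2n-\alpha+1}$, by the theorems of Whitney and Wall \cite{Wall}. Assume $n\geq4$.

We first show that, for the space $B$, the map $\theta$ vanishes on $\pi_n\tau_{\geq\alpha}X$. Put $W=F^*S\otimes_A\tau_{\geq*}X$. We compute $\gr^kW$ by the normalized bar construction relative to $\gr^0A=H\Z_2$. Its terms are
\[
\Sigma^j\,\gr^gF^*S\otimes_{\Z_2}\gr^{e_1}A\otimes_{\Z_2}\cdots\otimes_{\Z_2}\gr^{e_j}A\otimes_{\Z_2}\Sigma^{e_0}H\pi_{e_0}X,
\]
where $g+e_0+\cdots+e_j=k$ and $e_1,\dots,e_j\geq1$. By (F3), the first factor has homotopy in degrees at most $g$. Each of the $j+1$ tensor products contributes at most one further degree. Hence $\gr^kW$ has homotopy in degrees at most $k+2j+1\leq3k+1$. It follows that $X/W^\alpha$ has homotopy in degrees at most $3\alpha-2$. This number is at most $n$ for $n\geq4$, so $\pi_nW^\alpha\to\pi_nX$ is injective.

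Let $x\in\pi_n\tau_{\geq\alpha}X$. By Theorem~\ref{thm:lift} with $E=S$, some element of $\pi_n\widetilde P^\alpha$ has the same image as $x$ in $\pi_nX$. By injectivity, the two images already agree in $\pi_nW^\alpha$. Tensoring \eqref{eq:theta} with $F^*S$, we conclude that $\theta(x)$ maps to zero in $\pi_n(V^t\otimes_AF^*S)^\alpha$. Lemma~\ref{lem:inj} gives $\theta(x)=0$.

Now let $M\to B$ be an $\alpha$-connected normal structure. The induced maps on $\Delta$ and $NX$ are $\alpha$-connected, so $V^\alpha(M)\simeq V^\alpha(B)$. By naturality, $\theta[M]=0$, and Lemma~\ref{lem:haefliger} proves (1).

Finally, $B$ has finite skeleta up to homotopy. By surgery below the middle dimension \cite[Section~3]{Kreck}, every $B$-bordism class has a representative whose map to $B$ is $\lfloor n/2\rfloor$-connected. Since $\alpha\leq\lfloor n/2\rfloor$, assertion (2) follows from (1).
\end{proof}

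\end{document}
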